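# On the fastest rate of convergence in the inviscid limit for the Navier-Stokes equations

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine how close a Navier-Stokes flow with no-slip walls can be to a smooth Euler flow which slips along the boundary. Prandtl's theory gives the distance $\nu^{1/4}$ in the energy norm. We show that the optimal exponent is $3/10$. More generally, for $2\le p<\infty$, every Leray-Hopf solution whose datum and force are close to those of the Euler flow stays at $L^p$ distance at least $c\,\nu^{(p+1)/(p(p+3))}$ from it. This requires no analyticity, symmetry, or stability assumption. In three dimensions the bound is attained, for every such $p$, by solutions stirred by a weak transverse force. Their boundary layers have thickness $\nu^{(p+1)/(p+3)}$, between the scales of Prandtl and Kato.

CONTENTS

1. Introduction
2. The error and the size of the perturbation
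3. Main results
4. Two bounds for the dissipation
5. A stationary boundary layer
6. The size of the force
7. Proof of Theorem 3.1
8. Proofs of Theorems 3.2 and 3.3

## 1. Introduction

We study the Navier-Stokes system

$$\partial_t u-\nu\Delta u+u\cdot\nabla u+\nabla \pi=f^{\nu},\qquad \operatorname{div}u=0, \tag{1.1}$$

$$u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0^\nu. \tag{1.2}$$

Here $\Omega$ is a smooth bounded domain or a periodic channel, in dimension two or three. We compare $u$ with a smooth solution of the Euler equations

$$\partial_t u^{\rm E}+u^{\rm E}\cdot\nabla u^{\rm E}+\nabla \pi^{\rm E}=f,\qquad \operatorname{div}u^{\rm E}=0,\qquad u^{\rm E}\cdot n|_{\partial\Omega}=0. \tag{1.3}$$

The aim is to find the smallest possible order of magnitude of $u-u^{\rm E}$ as $\nu\to0$.

**1.1. Previous results.** Kato [10] proved that $u\to u^{\rm E}$ in the energy norm exactly when the dissipation in a layer of width $O(\nu)$ tends to zero. It is not known whether this always happens; see [9] for a recent account. Vasseur and Yang [19] obtained unconditional upper bounds on the separation, but these do not vanish with $\nu$.

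Prandtl's ansatz describes $u-u^{\rm E}$ as a layer of thickness $\sqrt\nu$, which has $L^p$ norm of order $\nu^{1/(2p)}$. Sammartino and Caflisch [17] justified it for analytic data, and Maekawa [14] for vorticity supported away from the wall. Kukavica, Nguyen, Vicol, and Wang [12] treated data which are analytic only near the wall. Concave shear layers are stable in Gevrey classes [5]. The same rate appears for symmetric flows [6, 15], and we refer to [11] for a discussion of $\nu^{1/4}$ as the natural rate in the energy norm.

At Sobolev regularity the ansatz can fail [7, 8]. The computations above then no longer constrain the error, from above or from below. In particular, they leave open whether a layer which is not laminar can be closer to the Euler flow than a laminar one.

**1.2. The present paper.** We answer this question in two steps.

First, we prove a lower bound for all Leray-Hopf solutions. A small error forces a thin layer, and hence a large dissipation. The dissipation is paid for by wall friction, whose momentum must be carried away by the error itself. This limits how small the error can be.

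Second, we construct flows which reach the bound. Weak streamwise vortices remove slow fluid from the wall and dilute it in a much thicker region. They increase the dissipation and decrease the distance to the Euler flow. The result is a sharp exponent for each $p\in[2,\infty)$, always larger than Prandtl's. For flows independent of the streamwise variable, we also find the optimal rate for the intermediate sizes of the perturbation.

The lower bound uses Kato's corrector and relative energy argument [10], on a scale much larger than his. The construction uses the classical reduction to a planar flow and a passive scalar; see [1, 3]. Rolls whose wavelength decreases toward the wall go back to Busse [2] and were developed for optimal heat transport in [4, 13]. We use the level sets of the scalar as coordinates, as in the theory of effective diffusivity [16, 20]. In our argument the level sets are prescribed, and the velocity is then found explicitly.

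This paper does not settle the convergence problem raised by Kato. The lower bound covers fixed data and forces, but the flows which attain it use a small force depending on $\nu$. We do not know whether Prandtl's rate can be beaten without such a force, or in two dimensions.

The paper is organized as follows. Section 2 fixes the setting and Section 3 states the results. Section 4 bounds the dissipation from both sides. Sections 5 and 6 construct the thin layer and estimate the force which maintains it. The theorems are proved in Sections 7 and 8.

## 2. The error and the size of the perturbation

**The Euler flow.** Let $u^{\rm E}$ and $f$ be smooth on $[0,T]\times\overline\Omega$ and satisfy (1.3). We assume that $u^{\rm E}$ slips somewhere, and we fix $T_1\in(0,T)$ such that

$$u^{\rm E}\not\equiv0\quad\text{on }(0,T_1)\times\partial\Omega. \tag{2.1}$$

**The Navier-Stokes flow.** We allow forces of the form

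$$f^\nu=f+g+\operatorname{div}F,\qquad g\in L^1(0,T;L^2),\quad F\in L^2(0,T;L^2).$$

Here $(\operatorname{div}F)_i=\partial_jF_{ij}$, and $F$ need not be symmetric. A Leray-Hopf solution is a divergence-free weak solution $u\in C_w([0,T];L^2)\cap L^2(0,T;H^1_0)$ of (1.1)–(1.2) such that, for every $t\in[0,T]$,

$$\frac12\|u(t)\|_2^2+\nu\int_0^t\|\nabla u\|_2^2\le\frac12\|u_0^\nu\|_2^2+\int_0^t\!\!\int_\Omega\big((f+g)\cdot u-F:\nabla u\big). \tag{2.2}$$

Smooth divergence-free fields vanishing on $\partial\Omega$ are admissible test functions [18].

**The three quantities.** For $2\le p<\infty$, we denote the error and the dissipation by

$$w=u-u^{\rm E},\qquad e=\|w\|_{L^p((0,T)\times\Omega)},\qquad D=\nu\int_0^{T_1}\|\nabla u\|_2^2\,dt.$$

The perturbation of the datum and the force is measured by

$$P=\|u_0^\nu-u^{\rm E}(0)\|_2^2+\|g\|_{L^1L^2}^2+\nu^{-1}\|F\|_{L^2L^2}^2. \tag{2.3}$$

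This is the quantity which appears in the standard energy estimate. It vanishes when (1.1) and (1.3) have the same datum and force. Finally, set

$$\gamma_p=\frac{p+1}{p(p+3)}.$$

Note that $\gamma_2=3/10$ and $\frac1{2p}<\gamma_p<\frac1p$.

REMARK 2.1 (**Implicit constants**). Constants in $\lesssim$ may depend on $\Omega$, $T$, $T_1$, $u^{\rm E}$, $p$, and the number $K$ below. They are independent of $\nu$, of the solution $u$, and of the lengths $\delta$, $h$, and $H$. The viscosity is always assumed sufficiently small.

## 3. Main results

The first result is the lower bound.

THEOREM 3.1. *Let $2\le p<\infty$ and $K\ge1$, and assume (2.1). Every Leray-Hopf solution with $P\le K\nu^{3/(p+3)}$ satisfies*

$$\|u-u^{\rm E}\|_{L^p((0,T)\times\Omega)}\gtrsim\nu^{\gamma_p}. \tag{3.1}$$

*If the reverse bound $e\lesssim\nu^{\gamma_p}$ also holds, then $D\approx\nu^{2/(p+3)}$.*

For the remaining results, let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and take

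$$\Omega=\{(x,y,z)\in\mathbb T\times(0,1)\times\mathbb T\},\qquad u^{\rm E}=(U(y),0,0),\qquad f=0. \tag{3.2}$$

The profile $U$ is any smooth function with $(U(0),U(1))\ne(0,0)$. Given a length $H$, we define a second length $h$ by

$$\nu^{1/2}\le H\le\nu^{1/(p+3)},\qquad h^{1+1/p}H^{1-1/p}=\nu. \tag{3.3}$$

As $H$ increases through this range, $h$ decreases from $\nu^{1/2}$ to $\nu^{(p+1)/(p+3)}$.

THEOREM 3.2. *Let $2\le p<\infty$, and assume (3.2)–(3.3). There is a smooth force $f^\nu$ with the following properties.*

*(i) It has no $x$ component, is independent of $x$, and is supported within distance $2H$ of the walls.*

*(ii) With $u_0^\nu=u^{\rm E}$, we have $P\lesssim H^3$. If $p=2$, then also $\|f^\nu\|_{L^1L^2}\lesssim H^{3/2}$.*

*(iii) The problem (1.1)–(1.2) with this datum has a bounded Leray-Hopf solution, independent of $x$ and smooth for $t>0$, such that*

$$\sup_{0\le t\le T}\|u(t)-u^{\rm E}\|_{L^p(\Omega)}\lesssim h^{1/p}. \tag{3.4}$$

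For $H=\nu^{1/(p+3)}$, Theorem 3.2 gives $P\lesssim\nu^{3/(p+3)}$ and $e\lesssim\nu^{\gamma_p}$. Thus (3.1) is sharp, with no logarithmic loss. For the other values of $H$, the rate (3.4) is optimal among flows with the same symmetry.

THEOREM 3.3. *Let $2\le p<\infty$ and $K\ge1$, and assume (3.2)–(3.3). Every Leray-Hopf solution which is independent of $x$ and has $P\le KH^3$ satisfies $e\gtrsim h^{1/p}$.*

Taking $p=2$ and $h=\nu^{2\gamma}$, so that $H=\nu^{2-6\gamma}$, we obtain the following statement in the energy norm.

COROLLARY 3.4. *Under (2.1), if the datum and the force are perturbed by $O(\nu^{3/10})$ in $L^2$ and $L^1L^2$ respectively, then*

$$\|u-u^{\rm E}\|_{L^2L^2}\gtrsim\nu^{3/10}.$$

*In the setting (3.2), for every $\gamma\in[1/4,3/10]$ there are solutions with $u_0^\nu=u^{\rm E}$ and*

$$\|f^\nu\|_{L^1L^2}\lesssim\nu^{3-9\gamma},\qquad \|u-u^{\rm E}\|_{L^\infty L^2}\approx\nu^{\gamma}.$$

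REMARK 3.1. For $\gamma<3/10$, the force in Corollary 3.4 is smaller than the error by a power of $\nu$. For every small $\eta>0$, a force of size $\nu^{3/4-\eta}$ already improves on Prandtl's rate by a power. By Theorem 3.3, a force of size $\nu^{3/4}$ cannot do so within this symmetry class.

REMARK 3.2. As $p\to\infty$, the exponent in the thickness $\nu^{(p+1)/(p+3)}$ tends to that of Kato's layer, while the exponent in the dissipation $\nu^{2/(p+3)}$ tends to zero.

## 4. Two bounds for the dissipation

Let $\varrho=\operatorname{dist}(\cdot,\partial\Omega)$ and $\Gamma_r=\{\varrho<r\}$. Fix a smooth function $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Throughout this section we assume $e<\infty$.

**4.1. The lower bound.** A small error requires a large gradient near the wall.

LEMMA 4.1. *There is $c_1>0$ such that $e\le c_1$ implies*

$$\nu\lesssim e^pD. \tag{4.1}$$

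PROOF OF LEMMA 4.1. By (2.1), there are $c_0,r_0>0$ such that

$$\int_0^{T_1}\!\!\int_{\Gamma_r}|u^{\rm E}|\ge c_0r,\qquad 0<r\le r_0.$$

We use $|u^{\rm E}|\le|u|+|w|$, Hölder's inequality, and the Poincaré inequality $\|u\|_{L^2(\Gamma_r)}\lesssim r\|\nabla u\|_2$. After division by $r$, these give

$$c_0\le C\Big(\frac{rD}{\nu}\Big)^{1/2}+Cr^{-1/p}e.$$

Letting $r\to0$ shows that $e\ne0$. Choose $r=(2Ce/c_0)^p$, which is at most $r_0$ if $c_1$ is small. The last term then equals $c_0/2$, and (4.1) follows. □

**4.2. The corrector.** For small $\delta>0$, define

$$b=\operatorname{div}\big(\varrho\,\chi(\varrho/\delta)\,S\big),\qquad S=u^{\rm E}\otimes\nabla\varrho-\nabla\varrho\otimes u^{\rm E}. \tag{4.2}$$

Since $S$ is skew-symmetric, $\operatorname{div}b=0$. With $\chi_1(r)=r\chi(r)$, we have

$$b=\chi_1'(\varrho/\delta)\,S\nabla\varrho+\delta\,\chi_1(\varrho/\delta)\operatorname{div}S.$$

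Hence $b$ is supported in $\overline{\Gamma_{2\delta}}$ and equals $u^{\rm E}$ on $\partial\Omega$. Since $|u^{\rm E}\cdot\nabla\varrho|\lesssim\varrho$, it satisfies

$$|b|+|\partial_tb|+|u^{\rm E}\cdot\nabla b|+\delta|\nabla b|\lesssim1. \tag{4.3}$$

**4.3. The upper bound.** Denote the quadratic term in the relative energy by

$$Q=\int_0^T\!\!\int_\Omega\big|\big(w\cdot\nabla(b-u^{\rm E})\big)\cdot w\big|.$$

PROPOSITION 4.2. *If $\delta$ is sufficiently small and $P\le\delta^3$, then*

$$D\lesssim\delta^2+\frac\nu\delta+\delta^{1-1/p}e+Q. \tag{4.4}$$

PROOF OF PROPOSITION 4.2. Set

$$X(t)=\nu\int_0^t\|\nabla u\|_2^2,\qquad M=\sup_{0\le t\le T}\|w(t)\|_2^2,$$

and write $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product. Add the Euler energy identity to (2.2), and subtract the weak formulation of (1.1) tested with $u^{\rm E}-b$. This yields

$$\begin{aligned}\frac12\|w(t)\|_2^2+X(t)\le{}&\frac12\|w(0)\|_2^2+\int_0^t\!\!\int\big(-(w\cdot\nabla u^{\rm E})\cdot w+\nu\nabla u:\nabla u^{\rm E}+g\cdot w-F:\nabla w\big)\\&-\langle u,b\rangle\Big|_0^t+\int_0^t\!\!\int\big(u\cdot\partial_tb+(u\cdot\nabla b)\cdot u+(f+g)\cdot b-(\nu\nabla u+F):\nabla b\big).\end{aligned}$$

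The field $b$ is divergence-free and tangent to the boundary, so (1.3) gives

$$\langle u^{\rm E},b\rangle\Big|_0^t=\int_0^t\!\!\int\big(u^{\rm E}\cdot\partial_tb+(u^{\rm E}\cdot\nabla b)\cdot u^{\rm E}+f\cdot b\big).$$

Also, $\int(w\cdot\nabla b)\cdot u^{\rm E}=-\int(w\cdot\nabla u^{\rm E})\cdot b$. Substituting these two identities, we obtain

$$\begin{aligned}\frac12\|w(t)\|_2^2+X(t)\le{}&\frac12\|w(0)\|_2^2-\langle w,b\rangle\Big|_0^t+Q\\&+\int_0^t\!\!\int\big(w\cdot(\partial_tb+u^{\rm E}\cdot\nabla b)-(w\cdot\nabla u^{\rm E})\cdot b\big)\\&+\int_0^t\!\!\int\big((\nu\nabla u+F):\nabla(u^{\rm E}-b)-F:\nabla u+g\cdot(w+b)\big).\end{aligned} \tag{4.5}$$

The terms at time zero are $O(P+P^{1/2}\delta^{1/2})=O(\delta^2)$. By (4.3), the second line of (4.5) is bounded by

$$C\int_0^T\!\!\int_{\Gamma_{2\delta}}|w|\lesssim\delta^{1-1/p}e.$$

Since $\|\nabla(u^{\rm E}-b)\|_2\lesssim\delta^{-1/2}$, the third line is bounded by a constant times

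$$\big(X(t)^{1/2}+P^{1/2}\big)\Big(\frac\nu\delta\Big)^{1/2}+P^{1/2}X(t)^{1/2}+P^{1/2}\big(M^{1/2}+\delta^{1/2}\big).$$

Let $Z=\nu/\delta+\delta^{1-1/p}e+Q$. Young's inequality and $P\le\delta^3$ now give

$$\|w(t)\|_2^2+X(t)\lesssim|\langle w(t),b(t)\rangle|+\delta^2+\delta^{3/2}M^{1/2}+Z. \tag{4.6}$$

We use (4.6) twice. First, $|\langle w(t),b(t)\rangle|\lesssim\delta^{1/2}M^{1/2}$, so taking the supremum in $t$ gives $M\lesssim\delta+Z$. Therefore

$$\delta^{3/2}M^{1/2}\lesssim\delta^2+Z.$$

Second, there is $t\in(T_1,T)$ with $\|w(t)\|_p\lesssim e$. At this time,

$$|\langle w(t),b(t)\rangle|\lesssim\delta^{1-1/p}e.$$

Since $D\le X(t)$, the inequality (4.4) follows from (4.6). □

## 5. A stationary boundary layer

In this section and the next we assume (3.2)–(3.3), and we work in the variables $(y,z)$ near the wall $y=0$. The mean over $z\in\mathbb T$ is denoted by a bar. We record that

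$$\nu\le h\le\nu^{1/2}\le H,\qquad H^{p+1}\le h,\qquad \nu\,(h/H)^{1-1/p}=h^2. \tag{5.1}$$

**5.1. The scales.** For $s\ge0$, define

$$a=\frac2{3p},\qquad \sigma(s)=h+s,\qquad \lambda(s)^2=h^2+\nu\Big(\frac{\sigma}{H}\Big)^{1-a},\qquad W(s)=\frac{\nu\sigma}{\lambda^2}. \tag{5.2}$$

At height $s$, the rolls will have wavelength of order $\lambda$ and speed at most of order $W$. Since $a<1/p$, the last identity in (5.1) gives $\lambda^2\le h^2+h\sigma$. Consequently,

$$h\le\lambda\lesssim\sigma,\qquad W\le\sigma^aH^{1-a},\qquad \int_s^\infty\frac{\lambda^2}{\sigma^2}\,ds'\lesssim\frac{\lambda(s)^2}{\sigma(s)}. \tag{5.3}$$

We also have $\lambda(s)\lesssim\sqrt\nu$ for $s\lesssim H$. Each of $\sigma,\lambda,W$ takes comparable values at comparable arguments.

For a function $q(s,z)$ and a weight $m(s)$, we write $q\prec m$ if

$$|\partial_s^i\partial_z^jq|\le C_{ij}\,m\,\sigma^{-i}\lambda^{-j},\qquad i,j\ge0.$$

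We use the same notation for functions of $(y,z)$, with the weights evaluated at $y$.

PROPOSITION 5.1. *There are smooth functions $\phi$ and $\psi$ on $[0,\infty)\times\mathbb T$, supported in $\{y\le2H\}$, such that $\phi|_{y=0}=1$, $\psi=0$ for $y\le h/2$, and*

$$\phi\prec\frac{\lambda^2}{h\sigma},\qquad \psi\prec\frac{\nu\sigma}{\lambda}. \tag{5.4}$$

*Near each height $y$, the function $\psi$ has a period in $z$ which divides $2\pi$ and is $O(\lambda(y))$. The velocity $v=(v_2,v_3)=(\partial_z\psi,-\partial_y\psi)$ satisfies*

$$v\cdot\nabla\phi=\nu\Delta\phi\qquad\text{for }0\le y\le H. \tag{5.5}$$

PROOF OF PROPOSITION 5.1. **Step 1. The level sets.** Fix a nonnegative $\beta\in C_c^\infty((1/2,4))$ with $\beta=1$ on $[1,2]$. For $n\ge0$ with $s_n:=2^nh\le4H$, let $k_n$ be the largest power of two not exceeding $1/\lambda(s_n)$. For small $\nu$ this is a positive integer. Define

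$$\xi(s,z)=\eta\sum_n s_n\,\beta(s/s_n)\cos(k_nz).$$

At most three terms are nonzero at any $s$. We fix the absolute constant $\eta>0$ so that $|\xi_s|\le1/2$. Then $\xi\prec\sigma$, and $\xi=0$ for $s\le h/2$. The relation

$$y=s+\xi(s,z) \tag{5.6}$$

defines a diffeomorphism $(s,z)\mapsto(y,z)$ of the half-cylinder. It satisfies $s/2\le y\le3s/2$, and its Jacobian $J=1+\xi_s$ lies in $[1/2,3/2]$.

The $k_n$ are powers of two. Hence, on any interval $r/4\le s\le4r$, the function $\xi$ has a common period in $z$ which divides $2\pi$ and is $O(\lambda(r))$. All functions constructed below inherit this property.

**Step 2. The profile.** On $0\le s\le4H$, set

$$A=\frac{1+\xi_z^2}{J},\qquad \kappa(s)=\overline{A}.$$

Since $\lambda\lesssim\sigma$, we have $A,\kappa\prec\sigma^2/\lambda^2$. We claim that

$$\kappa\gtrsim\frac{\sigma^2}{\lambda^2}. \tag{5.7}$$

For $s\le h$, this follows from $\kappa\ge2/3$ and $\sigma\le2\lambda$. Otherwise $s\in[s_n,2s_n]$ for some $n$ in the sum. Modes with different wavenumbers are orthogonal, and modes with equal wavenumbers have coefficients of the same sign. Therefore

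$$\overline{\xi_z^2}\ge\tfrac12\eta^2s_n^2k_n^2,$$

which proves (5.7). It follows that $1/\kappa\prec\lambda^2/\sigma^2$.

Define

$$G(s)=c\int_s^{4H}\frac{ds'}{\kappa(s')},$$

with $c$ chosen so that $G(0)=1$. Since $\kappa=1$ on $[0,h/2]$, we have $c\le2/h$. By (5.3),

$$G\prec\frac{\lambda^2}{h\sigma}. \tag{5.8}$$

**Step 3. The stream function.** Let $\phi_0(y,z)=G(s)$ and $\psi_0(y,z)=\Psi(s,z)$, where $\Psi$ is to be chosen. In the coordinates (5.6),

$$\partial_y=J^{-1}\partial_s,\qquad \partial_z|_y=\partial_z|_s-\xi_zJ^{-1}\partial_s. \tag{5.9}$$

Thus

$$\Delta\phi_0=J^{-1}\big(\partial_s(AG')-\xi_{zz}G'\big),\qquad \partial_z\psi_0\,\partial_y\phi_0-\partial_y\psi_0\,\partial_z\phi_0=J^{-1}G'\,\Psi_z.$$

Since $G'=-c/\kappa$, the pair $(\phi_0,\psi_0)$ satisfies the equation in (5.5) exactly when

$$\Psi_z=\nu\big(\kappa\,\partial_s(A/\kappa)-\xi_{zz}\big).$$

The right side has zero mean in $z$, because $\overline{A/\kappa}=1$. Writing $\partial_z^{-1}$ for the primitive with zero mean, we may therefore take

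$$\Psi=\nu\,\partial_z^{-1}\big(\kappa\,\partial_s(A/\kappa)\big)-\nu\,\xi_z. \tag{5.10}$$

We have $\kappa\,\partial_s(A/\kappa)\prec\sigma/\lambda^2$. By the periodicity in Step 1, the operator $\partial_z^{-1}$ gains a factor $\lambda$. Hence $\Psi\prec\nu\sigma/\lambda$. For $s\le h/2$ we have $A=\kappa=1$ and $\xi=0$, so $\Psi=0$ there.

**Step 4. The cutoff.** The region $y\le2H$ is contained in the image of $s\le4H$. By (5.9) and $\xi_z\prec\sigma/\lambda$, the bounds for $G$ and $\Psi$ also hold for $\phi_0$ and $\psi_0$ in the variables $(y,z)$. The functions

$$\phi=\chi(y/H)\,\phi_0,\qquad \psi=\chi(y/H)\,\psi_0$$

have all the stated properties. □

**5.2. The size of the layer.** Denote the residual of the stationary equation by

$$r=v\cdot\nabla\phi-\nu\Delta\phi.$$

LEMMA 5.2. *We have $\|v\|_2\lesssim H^{3/2}$, and*

$$\|\phi\|_p+\|v\|_p+\|r\|_p\lesssim h^{1/p},\qquad \|\nu\Delta\phi\|_p\lesssim\nu h^{-2}\,h^{1/p}. \tag{5.11}$$

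PROOF OF LEMMA 5.2. On the supports of these functions, $h\le\sigma\le3H$. By (5.4),

$$|\phi|\lesssim\frac h\sigma+\frac{\nu}{hH}\Big(\frac\sigma H\Big)^{-a}.$$

Since $p>1$ and $ap<1$, integration gives

$$\|\phi\|_p\lesssim h^{1/p}+\nu h^{-1}H^{1/p-1}=2h^{1/p},$$

where we used (3.3).

Next, (5.4) implies

$$v_2\prec W,\qquad v_3\prec\frac\nu\lambda=\frac{W\lambda}{\sigma}. \tag{5.12}$$

By (5.3), $|v|\lesssim H$. Therefore $\|v\|_2\lesssim H^{3/2}$, and $\|v\|_p\lesssim H^{1+1/p}\le h^{1/p}$ by (5.1).

Finally, (5.4) and (5.12) give

$$|v\cdot\nabla\phi|+|\nu\Delta\phi|\lesssim\frac{\nu}{h\sigma}.$$

Integrating proves the bound for $\nu\Delta\phi$. By (5.5), $r$ is supported in $H\le y\le2H$, so

$$\|r\|_p\lesssim\nu h^{-1}H^{1/p-1}=h^{1/p}.$$

This completes the proof. □

## 6. The size of the force

We now estimate the force needed to maintain the planar flow $v$. After removing the mean normal stress by a pressure, the nonlinear term is

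$$N=v\cdot\nabla v-\nabla\overline{v_2^2}.$$

LEMMA 6.1. *There is a smooth matrix field $\Phi$, supported in $\{y\le2H\}$, such that $N=\operatorname{div}\Phi$ and*

$$\nu^{-1}\|\Phi\|_2^2+\nu\|\nabla v\|_2^2\lesssim H^3. \tag{6.1}$$

*If $p=2$, then also*

$$\|N\|_2+\|\nu\Delta v\|_2\lesssim H^{3/2}. \tag{6.2}$$

PROOF OF LEMMA 6.1. By (5.12) and $\nu/\lambda^2=W/\sigma$, we have

$$|N|+|\nu\Delta v|\lesssim\frac{W^2}{\sigma}. \tag{6.3}$$

The normal component

$$N_2=\partial_y\big(v_2^2-\overline{v_2^2}\big)+\partial_z(v_2v_3)$$

has zero mean in $z$ and period $O(\lambda)$. Set

$$\Phi_{22}=0,\qquad \Phi_{23}=\partial_z^{-1}N_2,\qquad \Phi_{32}=v_2v_3,\qquad \Phi_{33}=v_3^2.$$

Then $\operatorname{div}\Phi=N$, and

$$|\Phi|+\nu|\nabla v|\lesssim\frac{\lambda W^2}{\sigma}=\frac{\nu W}{\lambda}.$$

By (5.3), the left side of (6.1) is at most a constant times

$$\int_0^{2H}\frac{\nu W^2}{\lambda^2}\,dy=\int_0^{2H}\frac{W^3}{\sigma}\,dy\le H^{3-3a}\int_0^{3H}\sigma^{3a-1}\,d\sigma\lesssim H^3.$$

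If $p=2$, then $a=1/3$ and

$$\int_0^{2H}\frac{W^4}{\sigma^2}\,dy\le H^{8/3}\int_0^{3H}\sigma^{-2/3}\,d\sigma\lesssim H^3.$$

Together with (6.3), this gives (6.2). □

## 7. Proof of Theorem 3.1

We may assume that $e$ is smaller than a fixed constant, since otherwise (3.1) is immediate. Choose

$$\delta=e^{p/(p+1)}+K^{1/3}\nu^{1/(p+3)}.$$

Then $\delta$ is small, and

$$P\le\delta^3,\qquad \nu\le\delta^3,\qquad e\le\delta^{1+1/p}.$$

By (4.3) and Hölder's inequality, which applies since $p\ge2$,

$$Q\lesssim\int_0^T\!\!\int_\Omega|w|^2+\frac1\delta\int_0^T\!\!\int_{\Gamma_{2\delta}}|w|^2\lesssim\delta^{-2/p}e^2\le\delta^2.$$

Every term on the right side of (4.4) is thus $O(\delta^2)$, and so

$$D\lesssim e^{2p/(p+1)}+\nu^{2/(p+3)}. \tag{7.1}$$

Combining (7.1) with Lemma 4.1, we obtain

$$\nu\lesssim e^{p(p+3)/(p+1)}+e^p\,\nu^{2/(p+3)}.$$

At least one of the two terms on the right is $\gtrsim\nu$. Either alternative gives $e\gtrsim\nu^{\gamma_p}$.

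If also $e\lesssim\nu^{\gamma_p}$, then (7.1) gives $D\lesssim\nu^{2/(p+3)}$, while (4.1) gives $D\gtrsim\nu^{1-p\gamma_p}=\nu^{2/(p+3)}$. □

## 8. Proofs of Theorems 3.2 and 3.3

PROOF OF THEOREM 3.2. **Step 1. The solution and its force.** We reflect the objects of Sections 5 and 6 across $y=1/2$, and mark the reflections by $\sharp$. In particular,

$$\phi^\sharp(y,z)=\phi(1-y,z),\qquad v^\sharp(y,z)=(-v_2,v_3)(1-y,z).$$

For small $\nu$, the two copies have disjoint supports. Put $V=v+v^\sharp$. Let $\zeta(t)$ be smooth and nondecreasing, with $\zeta(0)=0$ and $\zeta=1$ for $t\ge h^2/\nu$. Let $\theta(t,y,z)$ solve the linear problem

$$\partial_t\theta+\zeta V\cdot\nabla\theta=\nu\Delta\theta,\qquad \theta|_{y=0,1}=0,\qquad \theta|_{t=0}=U. \tag{8.1}$$

This function is smooth for $t>0$, bounded by the maximum principle, and satisfies the energy equality.

The field $u=(\theta,\zeta V)$ is then a bounded Leray-Hopf solution with datum $u^{\rm E}$ and pressure $-\zeta^2\overline{V_2^2}$. Its force is

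$$f^\nu=\big(0,\ \zeta'V+\zeta^2(N+N^\sharp)-\zeta\,\nu\Delta V\big).$$

This proves (i). To prove (ii), take

$$g=(0,\zeta'V),\qquad F=\zeta^2(\Phi+\Phi^\sharp)-\zeta\,\nu\nabla V,$$

with $F$ extended by zeros to a $3\times3$ matrix. Since $\int|\zeta'|\le1$, Lemmas 5.2 and 6.1 give $P\lesssim H^3$. For $p=2$, the bound on $\|f^\nu\|_{L^1L^2}$ follows from (6.2) and Lemma 5.2.

**Step 2. The error.** Define

$$\theta_{\rm a}=U(y)-U(0)\,\phi-U(1)\,\phi^\sharp.$$

This function vanishes on both walls. The remainder $R=\theta-\theta_{\rm a}$ also vanishes there, and it solves

$$\partial_tR+\zeta V\cdot\nabla R-\nu\Delta R=\mathcal S,\qquad R|_{t=0}=U(0)\,\phi+U(1)\,\phi^\sharp,$$

where

$$\mathcal S=-\zeta V_2U'+\nu U''+U(0)\big(\zeta r-(1-\zeta)\nu\Delta\phi\big)+U(1)\big(\zeta r^\sharp-(1-\zeta)\nu\Delta\phi^\sharp\big).$$

The factor $1-\zeta$ is supported in a time interval of length $h^2/\nu$. By (5.11) and $\nu\le h^{1/p}$, we have

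$$\|R(0)\|_p+\int_0^T\|\mathcal S\|_p\,dt\lesssim h^{1/p}.$$

Multiply the equation for $R$ by $|R|^{p-2}R$ and integrate. The transport term vanishes, and the diffusion term has a favorable sign. Hence

$$\sup_{t\le T}\|R(t)\|_p\le\|R(0)\|_p+\int_0^T\|\mathcal S\|_p\,dt\lesssim h^{1/p}.$$

Since

$$u-u^{\rm E}=\big(R-U(0)\phi-U(1)\phi^\sharp,\ \zeta V\big),$$

another application of (5.11) proves (3.4). □

PROOF OF THEOREM 3.3. We may again assume $e\le c_1$. Since $u$ is independent of $x$, the pair $(u_2,u_3)=(w_2,w_3)$ is a weak solution of the two-dimensional Navier-Stokes equations in the energy class. Its force is the transverse part of the $x$-average of $f^\nu$. The two-dimensional energy equality [18] gives

$$\sup_{t\le T}\|w_2(t)\|_2^2\lesssim P\lesssim H^3.$$

Take $\delta=K^{1/3}H$. For the shear flow (3.2), the corrector (4.2) has the form $b=(B(y),0,0)$. The integrand of $Q$ is therefore $|w_1w_2(B'-U')|$, and Hölder's inequality yields

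$$Q\lesssim\big(1+H^{-1}H^{1/2-1/p}\big)\,H^{3/2}\,e\lesssim H^{1-1/p}e.$$

Lemma 4.1 and Proposition 4.2 now give

$$\nu\lesssim e^p\Big(H^2+\frac\nu H+H^{1-1/p}e\Big).$$

Thus at least one of the following holds:

$$e^p\gtrsim\frac{\nu}{H^2},\qquad e^p\gtrsim H,\qquad e^{p+1}\gtrsim\nu H^{1/p-1}=h^{1+1/p}.$$

By (3.3) and (5.1), we have $\nu/H^2=h\,(h/H^{p+1})^{1/p}\ge h$ and $H\ge h$. Each alternative therefore implies $e^p\gtrsim h$. □
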